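# Almost reducibility of subcritical cocycles in any rank and with several frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avila's almost reducibility theorem says that subcritical one-frequency analytic $SL(2,\mathbb R)$ cocycles are almost reducible. We extend it in two directions. For one frequency, we prove it for $GL(m,\mathbb C)$, for every $m$ and every frequency, with estimates independent of the frequency. For several frequencies, we prove it for $SL(m,\mathbb C)$ and $SL(m,\mathbb R)$, for every frequency vector that is not exponentially Liouville. No closeness to a constant is assumed, and the loss in the width of analyticity is arbitrarily small.

## 1. Introduction

### 1.1. Definitions

Let $\mathbb T=\mathbb R/\mathbb Z$ and $\mathbb T^d_h=\{x+iy:x\in\mathbb T^d,\ |y|<h\}$, where $|\cdot|$ is the Euclidean norm. Write $\|F\|_h=\sup_{|\operatorname{Im}z|<h}\|F(z)\|$, $e(t)=e^{2\pi it}$ and $\|t\|_{\mathbb T}=\operatorname{dist}(t,\mathbb Z)$.

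A *cocycle of rank $m$* is a pair $(\alpha,A)$, where $\alpha\in\mathbb R^d$ and $A:\mathbb T^d_h\to GL(m,\mathbb C)$ is holomorphic. Its iterates and conjugates are defined by
$$A_0=I,\qquad A_{n+1}(z)=A(z+n\alpha)A_n(z)\quad(n\in\mathbb Z),\qquad A^B(z)=B(z+\alpha)A(z)B(z)^{-1}.$$

The cocycle is *subcritical on $\mathbb T^d_h$* if $\log\|A_n\|_r=o(|n|)$ as $n\to\pm\infty$, for every $r<h$. If $1,\alpha_1,\dots,\alpha_d$ are rationally independent, this is equivalent to the vanishing of all Lyapunov exponents $L_1(y)\ge\dots\ge L_m(y)$ of $(\alpha,A(\cdot+iy))$ for $|y|<h$. Indeed, if they vanish, then for each $y$ and $\varepsilon>0$ unique ergodicity gives $n$ with $\max_x\|A_{\pm n}(x+iy)\|<e^{\varepsilon n}$ [Fu]. This inequality persists for nearby $y$, and compactness gives uniformity.

The cocycle is *almost reducible on $\mathbb T^d_r$* if there are holomorphic maps $B_j:\mathbb T^d_r\to GL(m,\mathbb C)$ and a constant $V\in GL(m,\mathbb C)$ with $\|A^{B_j}-V\|_r\to0$.

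To preserve a structure group $G$ we allow period doubling, as usual. A *$G$-conjugacy* is a holomorphic map $B:\{z\in\mathbb C^d:|\operatorname{Im}z|<r\}\to GL(m,\mathbb C)$ such that $B(\mathbb R^d)\subset G$ and
$$B(z+l)=S_lB(z),\qquad S_l\text{ constant},\quad S_l^2=I\qquad(l\in\mathbb Z^d).$$
For $G=SL(2,\mathbb R)$ this forces $S_l=\pm I$, so these are the $PSL(2,\mathbb R)$-valued conjugacies of [A1].

Finally, put
$$\beta(\alpha)=\limsup_{p\in\mathbb Z^d,\ |p|\to\infty}\frac{-\log\|p\cdot\alpha\|_{\mathbb T}}{|p|}.$$
*Exponentially Liouville* means $\beta(\alpha)>0$. Every Diophantine vector, and hence almost every vector, has $\beta(\alpha)=0$.

### 1.2. Previous results

The Almost Reducibility Conjecture originates in [AJ]. It states that subcritical implies almost reducible when $d=1$, $\alpha$ is irrational and $A$ is $SL(2,\mathbb R)$-valued. Avila proved it for $\beta(\alpha)>0$ in [A1, Theorem 1.1] and, by a different method, for $\beta(\alpha)=0$ in [A2]. Ge [Ge] gave another proof for Schrödinger cocycles with $\beta(\alpha)=0$.

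In higher rank, Ge, Jitomirskaya and You [GJY, Proposition 5.1] recently used renormalization to prove almost reducibility of the subcritical one-frequency *unitary* cocycles arising in their work.

There is also a local theory, for cocycles close to a constant. It covers all irrational frequencies for one-frequency $SL(2,\mathbb R)$ cocycles [A1, HY]. For general rank and several frequencies, it assumes a Diophantine-type condition and a smallness condition depending on the frequency [E1, E2, Ch, WXYZ].

To my knowledge, the global statement was not known for general cocycles of rank $m\ge3$. Nor was it known for $d\ge2$, even for Schrödinger cocycles with Diophantine frequency vector.

### 1.3. New results

Call $G$ *classical* if $G=GL(m,\mathbb R)$ or $G=\{g\in GL(m,\mathbb K):g^*Jg=J\}$, where $\mathbb K\in\{\mathbb R,\mathbb C\}$ and $J$ is real orthogonal with $J^2=\pm I$. This includes $SL(2,\mathbb R)$, the real and Hermitian symplectic groups, and the unitary and orthogonal groups of any signature.

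**Theorem 1 (one frequency).** *Given $m$ and $0<r<h$, there is $c=c(m,r,h)$ with the following property. Let $\alpha\in\mathbb R$, let $A:\mathbb T_h\to GL(m,\mathbb C)$ be holomorphic, and suppose that*
$$\|A_n\|_h\le Ke^{\varepsilon|n|}\qquad(n\in\mathbb Z)$$
*with $K\ge1$ and $0<\varepsilon\le1$. Then there are a holomorphic $B:\mathbb T_r\to GL(m,\mathbb C)$ and a constant unitary matrix $U$ such that*
$$\|A^B-U\|_r\le c\varepsilon,\qquad \|B^{\pm1}\|_r\le cK\varepsilon^{-1/2}.$$
*If $A(\mathbb R)\subset G$ with $G$ classical, one may instead take $B$ to be a $G$-conjugacy and $U\in G$.*

*In particular, for every $m$ and every $\alpha$, a cocycle that is subcritical on $\mathbb T_h$ is almost reducible on $\mathbb T_r$ for every $r<h$.*

For $G=SL(2,\mathbb R)$ this contains both halves of Avila's theorem. Combined with [AJS], it characterizes almost reducibility in every rank.

**Corollary 2.** *Let $\alpha$ be irrational and let $A:\mathbb T_h\to GL(m,\mathbb C)$ be holomorphic.*

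*(a) $(\alpha,A)$ is almost reducible on $\mathbb T_r$ for every $r<h$ if and only if $L_1,\dots,L_m$ are constant on $(-h,h)$.*

*(b) Given $V\in GL(m,\mathbb C)$ and $r<h$, there is $\varepsilon_0>0$, independent of $\alpha$, such that $\|A-V\|_h<\varepsilon_0$ implies almost reducibility on $\mathbb T_r$.*

*(c) Suppose $(\alpha,A)$ is almost reducible on $\mathbb T_h$, and let $r<h$. Then every $(\alpha',A')$ with $\alpha'$ irrational and $|\alpha'-\alpha|+\|A'-A\|_h$ small enough is almost reducible on $\mathbb T_r$.*

**Theorem 3 (several frequencies).** *Given $d$, $m$, $0<r<h$ and $\kappa>0$, there is $\beta_0>0$ with the following property. Suppose that $\beta(\alpha)<\beta_0$ and that $A:\mathbb T^d_h\to SL(m,\mathbb C)$ is subcritical on $\mathbb T^d_h$. Then:*

*(a) $\|A_n\|_r=O(|n|^q)$, where $q=q(d,m,r,h)$.*

*(b) There are $\varepsilon_j\to0$, holomorphic maps $B_j:\mathbb T^d_r\to GL(m,\mathbb C)$, and constant matrices $V_j$ converging to a unitary matrix, such that*
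$$\|A^{B_j}-V_j\|_r\le\varepsilon_j,\qquad\|B_j^{\pm1}\|_r\le\varepsilon_j^{-\kappa}.$$
*If $A(\mathbb R^d)\subset SL(m,\mathbb R)$, one may instead take the $B_j$ to be $SL(m,\mathbb R)$-conjugacies and $V_j\in SL(m,\mathbb R)$.*

*In particular, if $\beta(\alpha)=0$, these conclusions hold for every $r<h$ and every $\kappa>0$.*

For $d\ge2$ some hypothesis on $\alpha$ is necessary, as Section 5 shows. We do not settle the case of rationally independent vectors with large $\beta(\alpha)$.

The proofs of the two theorems are independent of each other and of [A1, A2].

## 2. One frequency

We start from a Lyapunov metric, in which the cocycle is almost isometric. This is a standard device from Pesin theory; see [BN] for its use with continuous cocycles. We then replace it by the flat metric with the same boundary values. The interpretation of matrix factorization as a Dirichlet problem for flat metrics appears in [D].

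**Lemma 4 (Wiener–Masani).** *Let $\mathcal S=\{z\in\mathbb C:|\operatorname{Im}z|<s\}$. Let $H$ be a continuous Hermitian matrix function on $\partial\mathcal S$ with $a^{-2}I\le H\le a^2I$. There is a holomorphic $F:\mathcal S\to GL(m,\mathbb C)$ with $\|F^{\pm1}\|_s\le a$ whose boundary values satisfy $F^*F=H$ almost everywhere. Among bounded holomorphic factors with bounded inverse, $F$ is unique up to a constant unitary factor on the left.*

*Proof.* Map $\mathcal S$ conformally onto the disc. The factorization theorem of [WM, HL] says that a positive integrable matrix weight with integrable log-determinant equals $F^*F$ almost everywhere, where $F$ is in the Hardy class $H^2$ and $\det F$ is outer. Here $F$ and $1/\det F$ have bounded boundary values, so both are bounded. The maximum principle then gives $\|F^{\pm1}\|_s\le a$.

If $F_1$ is another factor, the maximum principle gives $\|Y^{\pm1}\|_s\le1$ for $Y=F_1F^{-1}$. Thus $Y^*=Y^{-1}$ is both holomorphic and antiholomorphic, hence constant. ∎

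### Proof of Theorem 1

Put $s=(r+h)/2$. Constants $c$ depend only on $m,r,h$.

**Step 1: an almost unitary conjugate.** For $|\operatorname{Im}z|=s$ define
$$H(z)=\sum_{n\in\mathbb Z}e^{-4\varepsilon|n|}A_n(z)^*A_n(z).$$
This function is continuous and $1$-periodic, and $I\le H\le a^2I$ with $a^2=2K^2/\varepsilon$. Since $A_n(z+\alpha)A(z)=A_{n+1}(z)$,
$$e^{-4\varepsilon}H(z)\le A(z)^*H(z+\alpha)A(z)\le e^{4\varepsilon}H(z).\tag{2.1}$$

Let $F$ be the factor from Lemma 4, normalized uniquely by requiring $F(0)$ to be positive definite. Since $H$ is periodic,
$$F(z+1)=MF(z)$$
for a constant unitary matrix $M$.

The function $\tilde A=A^F$ and its inverse are bounded and holomorphic on $\mathcal S$. By (2.1), their boundary values have norm at most $e^{2\varepsilon}$. Hence
$$\|\tilde A^{\pm1}\|_s\le e^{2\varepsilon}.\tag{2.2}$$

**Step 2: the derivative is small.** Fix $z_0$ with $|\operatorname{Im}z_0|<r$ and a unit vector $v$. By (2.2), the holomorphic function
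$$\psi(z)=e^{4\varepsilon}-v^*\tilde A(z_0)^{-1}\tilde A(z)v$$
has nonnegative real part, and $\psi(z_0)=e^{4\varepsilon}-1$. Carathéodory's inequality gives $|\psi'(z_0)|\le2(e^{4\varepsilon}-1)/(s-r)$. The norm of a matrix is at most twice its numerical radius, so
$$\|\partial_z\tilde A\|_r\le c\varepsilon.\tag{2.3}$$
Since $\tilde A(z+1)=M\tilde A(z)M^{-1}$, it follows that
$$\|[M,\tilde A]\|_r\le c\varepsilon.\tag{2.4}$$

**Step 3: restoring periodicity.** The spectrum of $M$ misses an open arc of length $2\pi/m$. Take a branch $\ell$ of the logarithm cut through the middle of that arc. On the spectrum of $M$, it is purely imaginary, and it can be chosen so that
$$|\ell(\lambda)|\le2\pi,\qquad|\ell(\lambda)-\ell(\lambda')|\le c|\lambda-\lambda'|.\tag{2.5}$$
Put $X=\ell(M)$, a skew-Hermitian matrix with $e^X=M$. Comparing entries in an orthonormal eigenbasis of $M$, we get $\|[X,\tilde A]\|_r\le c\varepsilon$ from (2.4) and (2.5).

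Set $B(z)=e^{-zX}F(z)$. Then $B$ is $1$-periodic, $\|B^{\pm1}\|_r\le ca$, and
$$\partial_zA^B=e^{-(z+\alpha)X}\bigl(\partial_z\tilde A-[X,\tilde A]\bigr)e^{zX}.$$
This derivative is bounded by $c\varepsilon$ for $|\operatorname{Im}z|<r$. By periodicity, $\|A^B-A^B(0)\|_r\le c\varepsilon$. By (2.2), the singular values of $A^B(0)$ lie in $[e^{-2\varepsilon},e^{2\varepsilon}]$. Take $U$ to be its unitary polar factor.

**Step 4: classical groups.** We first arrange that $F(\mathbb R)\subset G$.

If $A$ is real on $\mathbb R$, then $H(\bar z)=\overline{H(z)}$. Hence $\overline{F(\bar z)}$ is also a normalized factor of $H$, and uniqueness shows that $F$ is real on $\mathbb R$.

If $A$ preserves $J$ on $\mathbb R$, then $A(\bar z)^*JA(z)=J$ for all $z$. Define $H^\vee(z)=J^*H(\bar z)^{-1}J$. Then
$$A(z)^*H^\vee(z+\alpha)A(z)=J^*\bigl[A(\bar z)^*H(\bar z+\alpha)A(\bar z)\bigr]^{-1}J,$$
so $H^\vee$ satisfies (2.1) too. In Step 1, replace $H$ by the geometric mean $H\#H^\vee$. The geometric mean is symmetric, monotone and homogeneous, and it commutes with congruences and inversion [Bh, Chapter 4]. The new $H$ therefore satisfies (2.1), $a^{-2}I\le H\le a^2I$ and $H^\vee=H$. It retains the real symmetry when that is present. Now $J^*(F(\bar z)^*)^{-1}J$ is a normalized factor of $H$, so it equals $F$. This says that $F(\bar z)^*JF(z)=J$.

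In all cases $F(\mathbb R)\subset G$, and so $M\in G$. Choose $\gamma\in(0,\pi)$ at distance at least $\pi/(2m+2)$ from $0$, from $\pi$, and from $|\arg\lambda|$ for every eigenvalue $\lambda$ of $M$. In Step 3, use principal logarithms to define
$$\ell(\lambda)=\operatorname{Log}\lambda\ \text{ if }|\arg\lambda|<\gamma,\qquad\ell(\lambda)=\operatorname{Log}(-\lambda)\ \text{ otherwise}.$$
Then (2.5) holds and $\ell(\bar\lambda)=\overline{\ell(\lambda)}$. So $X$ is real if $M$ is real, and $X$ commutes with $J$ if $M$ does. Hence $e^{xX}\in G$ for real $x$.

We now have $B(z+1)=SB(z)$, where $S=e^{-X}M$ and $S^2=I$. Thus $B$ is a $G$-conjugacy, and Step 3 applies with period $2$. Uniqueness of the polar decomposition gives $U\in G$.

For the last assertion of the theorem, apply the estimate on an intermediate strip with $\varepsilon\to0$, and take a convergent subsequence of the unitary matrices. ∎

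### Proof of Corollary 2

The functions $L^k=L_1+\dots+L_k$ are convex in $y$. We use two results of [AJS], valid for irrational $\alpha$.

* The right derivatives of $L^k$ belong to $\frac{2\pi}{m!}\mathbb Z$ (Theorem 1.4 there).
* If $L_k(y_0)>L_{k+1}(y_0)$ and $L^k$ is affine near $y_0$, then the cocycle has a dominated splitting of index $k$ on the circle $\operatorname{Im}z=y_0$. This splitting extends holomorphically to a dominated splitting near that circle (Theorem 1.2 and Section 3 there).

We also use continuity of the exponents at a constant $V$, in the $C^0$ topology and uniformly in $\alpha$. This follows from the cone criterion: whenever $e^{-t}V$ is hyperbolic, all $C^0$-nearby cocycles are uniformly hyperbolic with the same unstable dimension.

(a) Conjugation preserves the exponents. If $A^{B_j}\to V$ on $\mathbb T_r$, the exponents therefore equal those of $V$ for all $|y|<r$.

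Conversely, suppose the exponents are constant. Dominated splittings of a given index are unique, so the local splittings glue together. They give a holomorphic invariant splitting over $\mathbb T_h$, with one summand for each distinct exponent $\lambda_i$. Holomorphic vector bundles over an annulus are trivial [Fo, Theorem 30.4]. So $A$ is holomorphically conjugate to a block diagonal cocycle $\bigoplus_iA^{(i)}$ in which every $e^{-\lambda_i}A^{(i)}$ is subcritical. Apply Theorem 1 to each block.

(b) If $\varepsilon_0$ is small, each $L^k$ has small oscillation on $(-h,h)$, uniformly in $\alpha$. By convexity, its slopes on $|y|<(r+h)/2$ have modulus less than $2\pi/m!$, so they vanish. Apply (a) on this strip.

(c) Let $s=(r+h)/2$, let $V$ be a limit of conjugates of $A$, and take $\varepsilon_0$ from (b) for the widths $r<s$. Fix $B$ with $\|A^B-V\|_h<\varepsilon_0/2$. For $(\alpha',A')$ close to $(\alpha,A)$ we have $\|B(\cdot+\alpha')A'B^{-1}-V\|_s<\varepsilon_0$, so (b) applies. ∎

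## 3. Several frequencies: polynomial growth

This section proves Theorem 3(a).

**Proposition 5.** *Given $d,m$ and $0<r<h$, there are $b>0$ and $q\in\mathbb N$ with the following property. If $\beta(\alpha)<b$ and $A:\mathbb T^d_h\to SL(m,\mathbb C)$ is subcritical, then $\|A_n\|_r=O(|n|^q)$.*

From now on, constants $C,C_1,C_2$ depend only on $d,m,r,h$. Constants $C_A$ may also depend on $(\alpha,A)$.

We measure growth by a concave sequence $Z_n$. A matrix inequality bounds its second differences by the fluctuations of a subharmonic function. We then bound those fluctuations by $Z_n$ itself, with a small coefficient, and close the estimate using weights.

### 3.1. A matrix inequality

The following lemma plays the role usually played by the avalanche principle [GS]. It needs no gap between singular values.

**Lemma 6.** *Let $P_0,\dots,P_{2m+1}$ be positive definite $m\times m$ matrices. For $0\le a\le m$, put $S_a=P_{a+1}+\dots+P_{a+m}$ and*
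$$I_a=\log\frac{\det(S_a+P_a)\,\det(S_a+P_{a+m+1})}{\det S_a\,\det(S_a+P_a+P_{a+m+1})}.$$
*Then $\min_aI_a\le m\log(6m^2+4)$.*

*Proof.* Write $X[v]=v^*Xv$. The parallel sum $X:Y=(X^{-1}+Y^{-1})^{-1}$ of Anderson and Duffin [AD] satisfies
$$(X:Y)[v]=\min_{x+y=v}\bigl(X[x]+Y[y]\bigr),\qquad\det X\det Y=\det(X+Y)\det(X:Y).$$
In particular $X:Y\le X$ and $X:Y\le Y$.

Put $L_a=P_a+\dots+P_m$ and $R_a=P_{m+1}+\dots+P_{m+1+a}$, with $L_{m+1}=R_{-1}=0$. Then $S_a=L_{a+1}+R_{a-1}$. Let $Q_a=L_a:R_a$ for $0\le a\le m$. If $j>a$ then $Q_j\le L_{a+1}$, and if $j<a$ then $Q_j\le R_{a-1}$. Thus $Q_j\le S_a$ for all $j\ne a$.

Let $Q=\sum_{j=0}^mQ_j$. The $m+1$ numbers $\operatorname{tr}(Q^{-1}Q_j)$ sum to $m$, so for some $a$ we have $Q_a\le\frac m{m+1}Q$. For this $a$,
$$Q_a\le m\sum_{j\ne a}Q_j\le m^2S_a.$$

Set $X=S_a+P_a=L_a+R_{a-1}$ and $Y=S_a+P_{a+m+1}=L_{a+1}+R_a$. Given $v$, choose $x+y=v$ with $L_a[x]+R_a[y]=Q_a[v]$. We have
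$$R_{a-1}[x]\le2R_{a-1}[v]+2R_a[y],\qquad L_{a+1}[y]\le2L_{a+1}[v]+2L_a[x].$$
Hence $X[x]+Y[y]\le3Q_a[v]+2S_a[v]$, and so $X:Y\le(3m^2+2)S_a$. Also $X+Y\le2(S_a+P_a+P_{a+m+1})$. The determinant identity finishes the proof. ∎

### 3.2. A concave sequence

For $n\ge1$ and $|y|<h$ define
$$u_n(z)=\log\det\sum_{j=0}^{n-1}A_j(z)^*A_j(z),$$
$$Z_n(y)=\int_{\mathbb T^d}u_n(x+iy)\,dx,\qquad\delta_n(y)=\int_{\mathbb T^d}|u_n(x+iy)-Z_n(y)|\,dx.$$
We have $0=u_1\le u_2\le\cdots$, so $\delta_n\le2Z_n$. By the Cauchy–Binet formula, $e^{u_n}$ is a sum of squared moduli of holomorphic functions. Thus $u_n$ is smooth and plurisubharmonic, and in particular $\Delta u_n\ge0$. Since $\det A=1$,
$$\log\det\sum_{j=l}^{l+n-1}A_j(z)^*A_j(z)=u_n(z+l\alpha).\tag{3.1}$$

For $P\ge0$, the quantity $\log\det(S+P)-\log\det S=\log\det(I+P^{1/2}S^{-1}P^{1/2})$ decreases as $S>0$ increases. With (3.1), this gives
$$\nu_n:=2Z_n-Z_{n-1}-Z_{n+1}\ge0\qquad(n\ge2).$$
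So $Z_n$ is concave in $n$, and $Z_n/(n-1)$ is nonincreasing. Both $u_n(z)$ and $u_n(z+\alpha)$ are at most $u_{n+1}(z)$. Hence, for $n\ge2$,
$$\int_{\mathbb T^d}|u_n(x+\alpha+iy)-u_n(x+iy)|\,dx\le2(Z_{n+1}-Z_n)\le\frac{2Z_n}{n-1}.\tag{3.2}$$

Subcriticality gives $Z_n=o(n)$. Therefore $Z_{n+1}-Z_n=\sum_{i>n}\nu_i$, and $Z_n=\sum_{i\ge2}(\min(i,n)-1)\nu_i$. For $j,k\ge1$ put
$$E_j=\sum_{2^j\le i<2^{j+1}}i\,\nu_i,\qquad\Gamma_{kj}=\min(1,2^{k-j}).$$
We obtain
$$Z_{2^k}\le\sum_{j\ge1}\Gamma_{kj}E_j,\qquad\sum_{j\ge1}2^{-j}E_j\le2Z_2.\tag{3.3}$$

**Lemma 7.** *For all $k$ large enough in terms of $m$, and all $|y|<h$,*
$$E_k\le C+C2^{-k}\sum_{n=2^{k-2}}^{2^{k+3}}\delta_n.$$

*Proof.* Apply Lemma 6 to $P_t=\sum_{tn\le j<(t+1)n}A_j(z)^*A_j(z)$. By (3.1), every $I_a(x+iy)$ has the same mean in $x$, namely
$$D_n=2Z_{(m+1)n}-Z_{mn}-Z_{(m+2)n}=\sum_i\bigl(n-|i-(m+1)n|\bigr)_+\nu_i.$$
Integrating the inequality $D_n\le\min_aI_a+\sum_a|I_a-D_n|$ in $x$ gives
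$$D_n\le C+(m+1)\bigl(\delta_{mn}+2\delta_{(m+1)n}+\delta_{(m+2)n}\bigr).\tag{3.4}$$

Sum (3.4) over all $n$ with $2^{k-1}\le(m+1)n\le2^{k+2}$. These $n$ are at least $t=2^{k-1}/(m+1)$. For each $i\in[2^k,2^{k+1})$, at least $t/(m+1)-1$ of them satisfy $|i-(m+1)n|\le t/2$. So the total coefficient of $\nu_i$ on the left is at least $4^k/C$, and the left side is at least $2^kE_k/C$. The right side is at most $C2^k+C\sum_{n=2^{k-2}}^{2^{k+3}}\delta_n$. ∎

### 3.3. Bounding the fluctuations

As in [BG], we control low Fourier modes by almost invariance and high modes by subharmonicity. Put
$$\Psi(K)=\sum_{0<|p|\le K}\|p\cdot\alpha\|_{\mathbb T}^{-1}.$$
A *weight* is a function $\rho=w^2$, with $w$ real, smooth and compactly supported in $\{|y|<h\}$. Write $\rho^\sharp=|\nabla w|^2+|w\Delta w|$, so that $|\Delta\rho|\le2\rho^\sharp$. Integrals without a specified variable are taken with respect to $y$.

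**Lemma 8.** *For every weight, every $n\ge2$ and every $K\ge1$,*
$$\int\rho\,\delta_n\le C\int\Bigl(\frac{\rho^\sharp}{K^2}+\frac{\Psi(K)}n\rho\Bigr)Z_n.$$

*Proof.* Let $v=u_n-Z_n$ and $f=\rho v$. Norms are taken in $L^1(\mathbb T^d\times\mathbb R^d)$, so $\|f\|_1=\int\rho\delta_n$.

Fix a smooth function $\varphi$ on $\mathbb R^{2d}$, supported in the unit ball and equal to $1$ near $0$. Let $\Pi$ be the Fourier multiplier $\varphi(\xi/K)$ in the variables $(x,y)$. It is convolution with a kernel of $L^1$ norm at most $C$, and it annihilates the $x$-modes with $|p|>K$. The zero $x$-mode of $f$ vanishes. By (3.2), the other Fourier coefficients of $u_n(\cdot+iy)$ satisfy
$$|e(p\cdot\alpha)-1|\,|\hat u_n(p,y)|\le\frac{2Z_n(y)}{n-1}.$$
Therefore
$$\|\Pi f\|_1\le C\frac{\Psi(K)}n\int\rho Z_n.\tag{3.5}$$

Let $\mathcal E_0$ be the Schwartz function with Fourier transform $-(\varphi(\xi/2)-\varphi(\xi))/(4\pi^2|\xi|^2)$, and put
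$$\mathcal E=\sum_{l\ge0}(2^lK)^{2d-2}\mathcal E_0(2^lK\,\cdot).$$
Then $f-\Pi f=\mathcal E*\Delta f$. The $L^1(\mathbb R^{2d})$ norms of $\mathcal E$ and $\nabla\mathcal E$ are at most $CK^{-2}$ and $CK^{-1}$, respectively. Since
$$\Delta f=\rho\Delta v-v\Delta\rho+2\operatorname{div}(v\nabla\rho),$$
we get
$$\|f-\Pi f\|_1\le CK^{-2}\bigl(\|\rho\Delta v\|_1+\|v\Delta\rho\|_1\bigr)+CK^{-1}\|v\nabla\rho\|_1.\tag{3.6}$$

The function $\Delta u_n$ is nonnegative and has $x$-mean $\Delta Z_n$. Thus
$$\|\rho\Delta v\|_1\le2\int\rho\,\Delta Z_n=2\int Z_n\Delta\rho\le4\int\rho^\sharp Z_n.$$
Also $\|v\Delta\rho\|_1\le4\int\rho^\sharp Z_n$, because $\delta_n\le2Z_n$. Finally, $CK^{-1}|\nabla\rho|\le\frac12\rho+2C^2K^{-2}|\nabla w|^2$. So (3.6) gives
$$\|f-\Pi f\|_1\le\tfrac12\|f\|_1+CK^{-2}\int\rho^\sharp Z_n.$$
Together with (3.5), this proves the lemma. ∎

Suppose $\beta(\alpha)<b\le1$. Then $\Psi(K)=O(e^{bK})$. Apply Lemma 8 with $K=k/(4b)$ to each term in Lemma 7. For those terms, $Z_n\le16Z_{2^k}$ by concavity, and $\Psi(K)/n=O(e^{k/4}2^{-k})=o(k^{-2})$. Hence there is $k_0$, independent of the weight, such that
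$$\int\rho E_k\le C_1\int\rho+\frac1{k^2}\int\bigl(C_1b^2\rho^\sharp+\rho\bigr)Z_{2^k}\qquad(k\ge k_0).\tag{3.7}$$
The constant $C_1$ does not depend on $b$.

### 3.4. Proof of Proposition 5

We combine (3.3) and (3.7) using exponential weights, in the manner of Agmon estimates.

**The weights.** Let $\Omega=\{|y|<(r+h)/2\}$. Fix a smooth function $\zeta$ with values in $[0,1]$, compactly supported in $\{|y|<h\}$ and equal to $1$ on $\Omega$. Fix another such function $\chi$, equal to $1$ near $\operatorname{supp}\zeta$. Unless indicated otherwise, integrals below are over $\operatorname{supp}\chi$.

For integers $N,T\ge1$, put
$$g=\Bigl(1-\frac1N\Bigr)\frac{\zeta^4}{\zeta^4+(1-\zeta)^4},\qquad\tau_k=\frac{kT}{k+T},\qquad w_k=\chi\,2^{(g\tau_k-k)/2},\qquad\rho_k=w_k^2.$$
All constants below are independent of $N$ and $T$.

On $[0,1]$, the first two derivatives of $t^4/(t^4+(1-t)^4)$ are $O(t^2(1-t)^2)$. It follows that
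$$|\nabla g|^2+|\Delta g|^2\le Cg(1-g).$$
We also have $\tau_k^2/k^2\le\tau_k-\tau_{k-1}\le1$. Near every point, either $\chi\equiv1$ or $g\equiv0$. Differentiating $w_k$ and using $t\le1+t^2$ therefore gives
$$\rho_k^\sharp\le\bigl(\tau_k^2|\nabla g|^2+\tau_k|\Delta g|\bigr)\rho_k+C2^{-k}\le\bigl(1+C\tau_k^2g(1-g)\bigr)\rho_k+C2^{-k}.$$
So the coefficient $W_k=k^{-2}(C_1b^2\rho_k^\sharp+\rho_k)$ in (3.7) satisfies
$$W_k\le C_2b^2g(1-g)(\tau_k-\tau_{k-1})\rho_k+C_2k^{-2}(\rho_k+2^{-k}),\tag{3.8}$$
with $C_2$ independent of $b$.

**Summation over scales.** From the definitions,
$$\Gamma_{kj}\rho_k=2^{-g(\tau_j-\tau_k)}\rho_j\quad(k\le j),\qquad\Gamma_{kj}\rho_k\le2^{-(1-g)(k-j)}\rho_j\quad(k>j).$$
In particular $\Gamma_{kj}\rho_k\le\rho_j$. Also $\Gamma_{kj}2^{-k}\le2^{-j}$. Moreover,
$$\sum_{k=1}^jg(\tau_k-\tau_{k-1})2^{-g(\tau_j-\tau_k)}\le2\int_0^{\tau_j}g\,2^{-g(\tau_j-t)}\,dt\le3,\qquad\sum_{k>j}(1-g)2^{-(1-g)(k-j)}\le2.$$
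Now fix $b\le1$ with $5C_2b^2\le\frac14$, and enlarge $k_0$ so that $C_2\sum_{k\ge k_0}k^{-2}\le\frac14$. Then (3.8) yields, pointwise in $y$,
$$\sum_{k\ge k_0}\Gamma_{kj}W_k\le\tfrac12\rho_j+2^{-j}\qquad(j\ge1).\tag{3.9}$$

**Absorption.** Let $\Sigma=\sum_{j\ge1}\int\rho_jE_j$. This sum is finite by (3.3), since $\rho_j\le2^{T-j}$. We also have $\rho_j\le2^{-j/N}$. So the terms with $j<k_0$ contribute at most $C_A$, and $\sum_j\int\rho_j\le CN$.

Apply (3.7) with $\rho=\rho_k$ and sum over $k\ge k_0$. By (3.3) and (3.9),
$$\Sigma\le C_A+CN+\sum_{j\ge1}\int\bigl(\tfrac12\rho_j+2^{-j}\bigr)E_j\le C_A+CN+\tfrac12\Sigma+2\int Z_2.$$
Thus $\Sigma\le C_A+CN$, after enlarging the constants.

Let $T\to\infty$. On $\Omega$, the weight $\rho_j$ increases to $2^{-j/N}$. Since $\Gamma_{Nj}\le2\cdot2^{-j/N}$, monotone convergence and (3.3) give
$$\int_\Omega Z_{2^N}\le C_A+CN.$$
The function $u_{2^N}$ is nonnegative and subharmonic. The mean value inequality on balls of a fixed radius gives
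$$\sup_{\mathbb T^d_r}u_{2^N}\le C_A+CN.$$
For $1\le n<2^N$ we have $u_{2^N}\ge\log\det(I+A_n^*A_n)\ge2\log\|A_n\|$. Hence $\|A_n\|_r\le C_An^C$. Since $\det A=1$, we also have $\|A_{-n}\|_r\le\|A_n\|_r^{m-1}$. ∎

## 4. From polynomial growth to almost reducibility

We now prove Theorem 3(b). The conjugacy is built from Fourier transforms in time of the iterates, an idea used for periodic cocycles in [A1, Section 4]. Resonances are then removed by diagonal exponentials, as in [E1].

Put $s=(r+h)/2$ and $\eta=s-r$. Let $b$ and $q$ be given by Proposition 5 for the widths $s<h$. Let $\Lambda\ge2$ be a large number, to be fixed in terms of $d,m,r,h,\kappa$. Set
$$\beta_0=\min\bigl\{b,\ (4m\Lambda^{4m^2+1})^{-1}\bigr\}.$$
Assume $\beta(\alpha)<\beta_0$. Then $\|A_n\|_s\le C_A(1+|n|)^q$.

Throughout, $N$ is a sufficiently large integer and $K=\Lambda^{4m^2+1}\log N$. The choice of $\beta_0$ gives, for some $c_\alpha>0$,
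$$\|p\cdot\alpha\|_{\mathbb T}\ge c_\alpha N^{-1/2}>4m^2/N\qquad(0<|p|\le2mK).\tag{4.1}$$
We also use the standard tail estimate for bounded holomorphic functions on $\mathbb T^d_s$:
$$\Bigl\|\sum_{|p|>t}\hat f(p)e(p\cdot z)\Bigr\|_r\le Ce^{-\eta t}\|f\|_s.\tag{4.2}$$

### 4.1. Localized rows

For a row-valued function $f$, put $\mathcal Uf(z)=f(z+\alpha)A(z)$. Say that $f$ is *localized on* a closed arc $\mathcal J\subset\mathbb T$ if
$$f(z)=\sum_{n\in\mathbb Z}\hat\phi(n)\,vA_n(z)\tag{4.3}$$
for some constant row $v$ and some $\phi\in C^\infty(\mathbb T)$ supported in $\mathcal J$.

Applying $\mathcal U$ multiplies $\phi(t)$ by $e(t)$, so $\mathcal Uf$ is also localized on $\mathcal J$. If $A$ is real on $\mathbb R^d$, then $\bar f(z):=\overline{f(\bar z)}$ is localized on $-\mathcal J$.

**Lemma 9.** *Let $f_a$ be localized on $\mathcal J_a$ for $1\le a\le m$, and let $D$ be the determinant with rows $f_1,\dots,f_m$. Then $\hat D(p)=0$ unless $p\cdot\alpha\in\mathcal J_1+\dots+\mathcal J_m$.*

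*Proof.* For $f$ as in (4.3), polynomial growth shows that $\psi\mapsto\sum_n\widehat{\phi\psi}(n)vA_n(0)$ is a row-valued distribution on $\mathbb T$. It is supported in $\mathcal J$, and its value on $t\mapsto e(nt)$ is $\mathcal U^nf(0)$.

Since $\det A_n=1$,
$$D(n\alpha)=\det\bigl(\mathcal U^nf_1(0),\dots,\mathcal U^nf_m(0)\bigr).$$
Expanding the determinant shows that $D(n\alpha)$ is the value on $e(nt)$ of a signed sum of convolutions of distributions. This sum is supported in $\mathcal J_1+\dots+\mathcal J_m$.

The finite measure with mass $\hat D(p)$ at each point $p\cdot\alpha$ has the same values on all the $e(nt)$. Hence it equals this distribution. The points $p\cdot\alpha\in\mathbb T$ are distinct, so the lemma follows. ∎

### 4.2. Choosing a frame

Take a smooth partition of unity $(\phi_j)_{j\in\mathbb Z/N\mathbb Z}$ on $\mathbb T$, with $\phi_j$ supported within $1/N$ of $j/N$ and $\|\phi_j\|_{C^{q+2}}\le CN^{q+2}$. By (4.3), this decomposes each standard basis row into a sum of $N$ localized rows. For large $N$, each such row $f$ satisfies
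$$\|f\|_s,\ \|\mathcal Uf\|_s\le N^{q+3}.$$

Expand $1=\det I$ by multilinearity into $N^m$ determinants, and take means over $\mathbb T^d$. We find a matrix $F$, with rows $f_a$ localized within $1/N$ of points $\theta_a\in\mathbb T$, such that $D=\det F$ satisfies
$$|\hat D(0)|\ge N^{-m}.\tag{4.4}$$
Lemma 9 gives $\|\sum_a\theta_a\|_{\mathbb T}\le m/N$. Every mode of $D$ therefore satisfies $\|p\cdot\alpha\|_{\mathbb T}\le2m/N$. By (4.1),
$$\hat D(p)=0\qquad(0<|p|\le K).\tag{4.5}$$

For $1\le a,a'\le m$, let $Q_{aa'}$ be the determinant obtained from $F$ by replacing row $a'$ with $\mathcal Uf_a$. By Cramer's rule, these are the entries of $F(z+\alpha)A(z)\operatorname{adj}F(z)$.

In the complex case, let $\mathcal I=\{1,\dots,m\}$. In the real case, let $\mathcal I=\{\pm1,\dots,\pm m\}$ and $\theta_{-a}=-\theta_a$. In that case, also define $Q_{-a,a'}$ by replacing row $a'$ with $\bar f_a$; these are the entries of $\bar F\operatorname{adj}F$.

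By Lemma 9, for $a\in\mathcal I$ and $1\le a'\le m$, every mode $p$ of $Q_{aa'}$ satisfies
$$\|p\cdot\alpha-(\theta_a-\theta_{a'})\|_{\mathbb T}\le2m/N.\tag{4.6}$$

### 4.3. Removing resonances

By (4.1), for each $(a,a')\in\mathcal I^2$ there is at most one solution of (4.6) with $|p|\le K$. Call it $p_{aa'}$ when it exists. There are at most $4m^2$ such vectors. So for some $0\le l\le4m^2$, setting $R=\Lambda^l\log N$, no $|p_{aa'}|$ lies in $(R,\Lambda R]$. Note that $\log N\le R$ and $\Lambda R\le K$.

Join $a$ and $a'$ by an edge if $p_{aa'}$ exists and $|p_{aa'}|\le R$. We have $p_{aa}=0$ and $p_{a'a}=-p_{aa'}$. The sum $p$ of the labels around a simple cycle satisfies $|p|\le2mK$ and $\|p\cdot\alpha\|_{\mathbb T}\le4m^2/N$. Hence $p=0$ by (4.1). Summing labels along paths in each component gives vectors $p_a\in\mathbb Z^d$ with
$$|p_a|\le2mR,\qquad p_{aa'}=p_a-p_{a'}\ \text{ on every edge}.\tag{4.7}$$

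In the real case, $p_{-a,-a'}=-p_{aa'}$. We then replace $p_a$ by $(p_a-p_{-a})/2\in\frac12\mathbb Z^d$. This preserves (4.7) and ensures that $p_{-a}=-p_a$.

Call a function on $\{|\operatorname{Im}z|<r\}$:

* *tame* if its norm is at most $e^{CR}$;
* *negligible* if its norm is at most $e^{(C-\eta\Lambda)R}$;
* *nearly constant* if it is a tame constant plus a negligible function.

Here $C$ depends only on $d,m,r,h$, and in particular not on $\Lambda$. Only finitely many such constants occur below, and we take $\Lambda$ large compared with all of them.

By (4.2), (4.4) and (4.5), both $D$ and $1/D$ are nearly constant. So $F^{\pm1}$ are tame. Next, consider the modes of $Q_{aa'}$ with $|p|\le\Lambda R$. If $a$ and $a'$ are joined, the only possible one is $p_a-p_{a'}$. Otherwise there is none. In both cases, (4.2) shows that
$$e\bigl(-(p_a-p_{a'})\cdot z\bigr)\,\frac{Q_{aa'}(z)}{D(z)}\quad\text{is nearly constant}.\tag{4.8}$$

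Define
$$B(z)=\operatorname{diag}\bigl(e(-p_1\cdot z),\dots,e(-p_m\cdot z)\bigr)F(z).$$
Then $B^{\pm1}$ are tame. The $(a,a')$ entry of $A^B$ is $e(-p_a\cdot\alpha)$ times the function in (4.8). Hence $A^B$ is nearly constant. In the complex case $B$ is $\mathbb Z^d$-periodic.

### 4.4. Making the conjugacy real

In the real case, $B(z+l)=S_lB(z)$ for $l\in\mathbb Z^d$, where $S_l$ is diagonal with entries $\pm1$. The same relation holds for $\bar B$.

Since $p_{-a}=-p_a$, the $(a,a')$ entry of $Y=\bar BB^{-1}$ is the function in (4.8) for the pair $(-a,a')$. Thus $Y$ is nearly constant. A monic polynomial has maximum modulus at least $1$ on the unit circle. So there is $\lambda$ with $|\lambda|=1$ and $|\det(\lambda^2I+Y(0))|\ge1$. Both $\lambda I+\bar\lambda Y$ and its inverse are then nearly constant.

Replace $B$ by
$$\lambda B+\bar\lambda\bar B=(\lambda I+\bar\lambda Y)B.$$
This is a $GL(m,\mathbb R)$-conjugacy. It and its inverse are tame, and $A^B$ is still nearly constant. Changing the sign of a row if necessary, we may assume that $\det B>0$ on $\mathbb R^d$. Then $\det S_l=1$, so $\det B$ is $\mathbb Z^d$-periodic.

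### 4.5. Normalizing the constant

In both cases, $\log|\det A^B|$ has mean zero on $\mathbb T^d$. Choose a real point $x_0$ at which it vanishes, and put $V_0=A^B(x_0)$. Then $|\det V_0|=1$, and $A^B-V_0$ is negligible.

In the real case $\det V_0=1$, so $\det A^B-1$ is negligible. Divide $B$ by the holomorphic root $(\det B)^{1/m}$ that is positive on $\mathbb R^d$. This multiplies $A^B$ by $(\det A^B)^{-1/m}$, which is $1$ plus a negligible function. So we may assume that $B$ is an $SL(m,\mathbb R)$-conjugacy.

It remains to conjugate $V_0$ close to a unitary matrix. Write $\tilde A=A^B$. The iterates $\tilde A_n(z)=B(z+n\alpha)A_n(z)B(z)^{-1}$ are tame for $0\le n\le N$. Let $\mu=\max_{0\le n\le N}\|V_0^n\|$. The identity
$$\tilde A_n(z)-V_0^n=\sum_{j=0}^{n-1}V_0^{n-1-j}\bigl(\tilde A(z+j\alpha)-V_0\bigr)\tilde A_j(z)$$
gives $\mu\le e^{CR}+\mu e^{(C-\eta\Lambda)R}$. Hence $\mu$ is tame. Since $R=O(\log N)$, the number $\sigma=\mu^{1/N}\ge1$ tends to $1$ as $N\to\infty$.

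Put
$$H=\sum_{n=0}^{N-1}\sigma^{-2n}(V_0^n)^*V_0^n.$$
Then $I\le H\le N\mu^2I$, and
$$V_0^*HV_0=\sigma^2\bigl(H-I+\sigma^{-2N}(V_0^N)^*V_0^N\bigr)\le\sigma^2H.$$
Define
$$B_N=(\det H)^{-1/(2m)}H^{1/2}B,\qquad V_N=H^{1/2}V_0H^{-1/2}.$$
Then $\|V_N\|\le\sigma$ and $|\det V_N|=1$, so a subsequence of $(V_N)$ converges to a unitary matrix. In the real case, $B_N$ is an $SL(m,\mathbb R)$-conjugacy and $V_N\in SL(m,\mathbb R)$.

For a constant $C_*=C_*(d,m,r,h)>0$, we have proved that
$$\|B_N^{\pm1}\|_r\le e^{C_*R},\qquad\|A^{B_N}-V_N\|_r\le\varepsilon_N:=e^{-(\eta\Lambda-C_*)R}.$$
Fix $\Lambda$ so large that, in addition, $\kappa(\eta\Lambda-C_*)\ge C_*$. Then $\|B_N^{\pm1}\|_r\le\varepsilon_N^{-\kappa}$, and $\varepsilon_N\to0$ because $R\ge\log N$. This completes the proof of Theorem 3. ∎

## 5. A hypothesis on the frequency is needed when $d\ge2$

Theorem 1 holds for every $\alpha\in\mathbb R$, including rational $\alpha$. Its analogue for $d=2$ is false. Take $\alpha=0$ and
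$$A=I+vv^TJ,\qquad v(z)=\begin{pmatrix}\sin2\pi z_1\\ \sin2\pi z_2\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
Since $v^TJv=0$, we have $A_n=I+nvv^TJ$. So this $SL(2,\mathbb R)$ cocycle is subcritical on every $\mathbb T^2_h$.

For any holomorphic invertible $B$ on a ball around $0$,
$$A^B=I+ww^TJ,\qquad w=(\det B)^{-1/2}Bv.$$
Here $w(0)=0$, and the Jacobian determinant of $w$ at $0$ equals $4\pi^2$.

Suppose $A^{B_j}$ converged uniformly to a constant on the ball. Evaluating at $0$ shows that the constant is $I$. Since $\|ww^TJ\|=|w|^2$, the corresponding $w_j$ would tend to $0$ uniformly. Cauchy's estimates then contradict the fixed value of the Jacobian.
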